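# Counting and gossip in dynamic networks in subquadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider n nodes that broadcast O(log n)-bit messages over a connected graph which an adversary changes over time. Since 2010, the best worst-case bounds for counting the nodes exactly and for all-to-all dissemination (gossip) have been n^{2−o(1)} rounds. We give three subquadratic algorithms:

- exact counting and averaging in Õ(n^{5/3}) rounds against an oblivious adversary that may change the graph every round;
- deterministic gossip in O(n^{7/4}) rounds against any adversary that may change the graph every second round;
- a token-forwarding version of the latter, against an oblivious adversary.

The starting point is the column-stochastic mixing used in Xi and Khan's optimization method DEXTRA.

## 1. Introduction

### 1.1 Model

We use the model of Kuhn, Lynch and Oshman [KLO]. A set V of n ≥ 2 nodes has distinct identifiers in {1,…,U}, where U ≤ n^{O(1)}. The nodes know U, which fixes the word length, but do not know n. Node v has an input a_v ∈ {0,…,U}.

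In round t = 1, 2, … each node chooses one message of O(log U) bits, **without knowing its neighbors**. It then receives the messages of its neighbors in a connected undirected graph G_t. Every message includes its sender's identifier.

The adversary is *oblivious* if the sequence (G_t) is fixed before the nodes toss any coins. The sequence is *T-stable* if it changes only once every T rounds. In particular, 2-stable means G_{2i−1} = G_{2i} for all i.

In *counting*, every node must output n. In *k-gossip*, k tokens of O(log U) bits are placed arbitrarily, and every node must learn them all. An algorithm is *token-forwarding* if it only stores, copies and forwards tokens, at most one per message. "With high probability" (w.h.p.) means with probability at least 1 − U^{−c}, for any fixed c.

### 1.2 Best previous results

- Kuhn, Lynch and Oshman [KLO] solve counting and n-gossip deterministically in O(n²) rounds. Stability T gains a factor of T. Against an oblivious adversary they also count *approximately* in near-linear time. The recent discussion in [DV] still quotes O(n²) for exact counting with O(log n)-bit messages.
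- Haeupler and Karger [HK] use randomized network coding to obtain O(n²/log n) rounds. On T-stable sequences they gain a factor of about T², and they give weaker deterministic bounds. For constant T all these bounds are n^{2−o(1)}.
- Dutta et al. [DPRSV] show that token forwarding needs Ω(n²/log n) rounds for n-gossip if the adversary picks each graph after seeing that round's messages.
- Augustine et al. [AALPR] ask whether a fully distributed protocol can solve n-gossip in O(n^{2−ε}) rounds against an oblivious adversary. Their candidate, RAND-DIFF, lets neighbors know each other's token sets before sending. They obtain Õ(n^{3/2}) with a *centralized* algorithm and Õ(n^{5/3}) against a *restricted* adversary.
- For averaging on time-varying graphs, Nedić et al. [NOOT] reach accuracy ε in O(n² log(1/ε)) steps. Olshevsky [O, §4.2] notes a quadratic lower bound for a restricted class of algorithms and leaves the general scaling open.

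Faster algorithms are known for well-mixed initial states [DPRSV] and randomly perturbed graphs [DFGN]. There are also sublinear algorithms for T-interval connected networks of small diameter [JY, HJSWY]. We claim no improvement in those regimes.

### 1.3 New results

**Theorem 1.** Against an oblivious adversary, with no stability assumption, all nodes can compute n, Σa_v and the average exactly, and halt, in O(n^{5/3} log^{1/3} n) rounds w.h.p. If a bound N ≥ n is known, there is an algorithm that never errs and takes O(N^{5/3}) rounds in expectation.

**Theorem 2.** There is a deterministic algorithm with which, on every 2-stable sequence, all nodes learn all identifiers and inputs, and halt, in O(n^{7/4}) rounds. If n and k ≤ n are known up to constant factors, k-gossip takes O(n k^{3/4} (log n / log 2k)²) rounds.

Since the algorithm is deterministic, Theorem 2 holds against fully adaptive adversaries. It lets the nodes compute any function of their inputs.

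**Theorem 3.** Against an oblivious adversary on 2-stable sequences, a distributed token-forwarding algorithm, with O(log n) control bits per message, solves n-gossip in O(n^{7/4} log^{2/3} n) rounds w.h.p.

Stability is used only to let neighbors exchange an identifier and one counter before sending data. So Theorems 2 and 3 also hold when the graph changes every round, provided that this O(log n)-bit exchange is allowed. With that exchange in place of RAND-DIFF's knowledge of entire token sets, Theorem 3 answers the question of [AALPR] affirmatively.

To my knowledge, no O(n^{2−ε}) bound was known in any of the three settings.

### 1.4 The idea, and credit

DEXTRA [XK] removes the need for balanced, doubly stochastic mixing. It mixes with a matrix that is only column-stochastic, so that totals are conserved. It applies the same matrix to a vector y that starts at all ones, and y records the resulting imbalance. This is the push-sum device of [KDG].

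In DEXTRA the imbalance is an obstacle imposed by the network. We create it deliberately, using column-stochastic matrices with 0/1 entries. The mass then concentrates on a few nodes, y records how many nodes each of them represents, and only those few need to be heard. This gives Theorem 1.

Theorem 2 applies conservative transfers to coded symbols. Because symbols are moved and not copied, many nodes come to hold *different* symbols, and this forces many useful transmissions per round. We do not use DEXTRA's gradient correction.

Several other ingredients have precedents:

- Aggregation by coalescing tokens appears in [SA], and lazy walks on dynamic graphs in [AKL].
- Lemma 1 uses the classical duality with the voter model, and a concave potential in the spirit of [BGKM].
- The balancing rule is a variant of the one in [NOOT], and the polynomial buckets are from [KS].
- Gathering before broadcasting is from [HK], and balancing before spreading is from the centralized algorithm of [AALPR].
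- The final verification step is from [KLO].

**Flooding.** In a *flood*, every node repeatedly broadcasts the smallest value it has seen. By connectivity, after r rounds each node has been reached by at least min(n, r+1) nodes, itself included. So if N ≥ n, an N-round flood tells everyone the global minimum.

## 2. Exact counting: proof of Theorem 1

### 2.1 The algorithm

Assume for now that N ≥ n is known. Node u starts with (x_u, y_u) = (a_u, 1) and an empty list Γ_u.

**Concentration (τ rounds).** In each round, node u does the following.

1. It picks a target. Each member of Γ_u is picked with probability 1/(2N). With the remaining probability there is no target.
2. It broadcasts the target's identifier and (x_u, y_u).
3. If it hears from its target in this round, it replaces its pair by (0,0).
4. It adds to its pair all received pairs addressed to u, and adds all identifiers it heard to Γ_u.

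**Collection.** The nodes repeat N-round floods. Each flood announces the smallest triple (u, x_u, y_u) with y_u > 0 that has not yet been announced. They stop when a flood announces nothing.

Let π_t(u) be the target of u in round t if that target is a current neighbor, and let π_t(u) = u otherwise. Edges are undirected, so u hears its target exactly when the target hears u. The round therefore performs

x ← A_t x,  y ← A_t y,  where (A_t)_{vu} = 1[π_t(u) = v].

The matrix A_t is column-stochastic, and y_u = 0 implies x_u = 0. So the announced pairs always sum to (Σa_v, n), and the ratio of the two sums is the average.

The algorithm takes τ + N(Z+1) rounds, where

Z = |π_τ ∘ ⋯ ∘ π_1(V)|.

It remains to bound Z.

### 2.2 A coalescence bound

**Lemma 1.** Let H_1,…,H_τ be fixed graphs on V, and suppose that H_t can be made connected by adding ν_t edges. Let the values π_t(u) be independent. Suppose π_t(u) equals each H_t-neighbor of u with probability 1/(2N), and equals u otherwise. Then for 2 ≤ K ≤ n,

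$$\Pr[Z\ge K]\le \frac{64Nn^2}{K^2\tau}+\frac{4\sum_t\nu_t}{K\tau}.$$

*Proof.* Put θ = K/(4n) and z = 1 − θ.

We first consider one step. Fix S ⊆ V and let p_w = Pr[π_t(w) ∈ S]. The transition probabilities are symmetric, so Σ_w p_w = |S|. For p ∈ [0,1],

$$\ln(1-\theta p)-p\ln(1-\theta)=\sum_{j\ge1}\frac{\theta^j(p-p^j)}{j}\ge\frac{\theta^2}{2}p(1-p).$$

By independence,

$$\mathbb E\,z^{|\pi_t^{-1}(S)|}=\prod_w(1-\theta p_w)\ge z^{|S|}\Big(1+\frac{\theta^2}{2}\sum_w p_w(1-p_w)\Big)\ge z^{|S|}.\tag{1}$$

Call S *good* if |S| ≤ 2n/K and some edge uv of H_t has u ∈ S and v ∉ S. For such an edge, both p_v and 1 − p_u lie in [1/(2N), 1/2]. Hence Σp_w(1−p_w) ≥ 1/(2N). Also z^{|S|} ≥ 1 − θ|S| ≥ 1/2. So for good S,

$$\mathbb E\,z^{|\pi_t^{-1}(S)|}\ge z^{|S|}+\frac{\theta^2}{8N}.\tag{2}$$

Now run time backwards. Let 𝒫_t be the partition of V into the nonempty fibers of π_τ ∘ ⋯ ∘ π_{t+1}, so that 𝒫_τ consists of singletons. The parts of 𝒫_{t−1} are the nonempty sets π_t^{−1}(S) with S ∈ 𝒫_t. Thus |𝒫_t| ≥ |𝒫_0| = Z. Moreover, π_t is independent of 𝒫_t. Define

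$$\Psi_t=\sum_{S\in\mathcal P_t}\big(1-z^{|S|}\big).$$

Then Ψ_τ = nθ and Ψ_0 ≥ 0. An empty set would contribute zero to this sum.

Suppose |𝒫_t| ≥ K. Then at least K/2 parts have size at most 2n/K, and every part is a proper subset of V. A part with no outgoing edge in H_t must contain an endpoint of one of the ν_t added edges. So at least K/2 − 2ν_t parts are good. Applying (2) to the good parts and (1) to all others gives

$$\mathbb E[\Psi_t-\Psi_{t-1}]\ge\frac{\theta^2}{8N}\Big(\frac K2\Pr[Z\ge K]-2\nu_t\Big).$$

Summing over t,

$$\frac{K\tau}{2}\Pr[Z\ge K]\le\frac{8Nn}{\theta}+2\sum_t\nu_t=\frac{32Nn^2}{K}+2\sum_t\nu_t.\qquad∎$$

### 2.3 Running time

Let H_t consist of the edges of G_t that have already appeared in an earlier round of the concentration phase. These graphs, and the lists Γ_u, do not depend on the coins. The maps π_t of the algorithm therefore have the distribution required by Lemma 1.

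Take ν_t to be the number of edges that appear for the first time in round t. Each pair of nodes is new at most once, so Σν_t ≤ n²/2. Hence for every K ≥ 2 (the case K > n being trivial),

$$\Pr[Z\ge K]\le\frac{66N^3}{K^2\tau}.\tag{3}$$

With τ = ⌈N^{5/3}⌉ we get

E Z ≤ 1 + Σ_{K≥2} min(1, 66N^{4/3}/K²) = O(N^{2/3}).

This proves the second statement of Theorem 1.

For the high-probability bound, take K = ⌈(N² log₂ U)^{1/3}⌉. Run ⌈c log₂ U⌉ blocks of ⌈132N³/K²⌉ rounds each. Bound (3) applies to each block separately. So, independently for each block, the composite map of the block has image smaller than K with probability at least 1/2.

The image of a composition is no larger than the image of any of its factors. Hence Z < K with probability at least 1 − U^{−c}. The total time is then O(N^{5/3} log^{1/3} U).

The next lemma, a standard size estimate, supplies N and completes the proof of Theorem 1.

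**Lemma 2.** Against an oblivious adversary, in O(n log U) rounds the nodes can w.h.p. agree on a power of two N with n ≤ N < 8n.

*Proof.* For N = 2, 4, 8, …, run ⌈C log U⌉ trials, where C is a large constant. In a trial, each node marks itself with probability 1/N, and the presence of a mark is flooded for N rounds. A node stops if it saw a mark in fewer than half of the trials.

If N < n, a given node sees a mark with probability at least 1 − (1−1/N)^N > 0.6. If N ≥ n, all nodes see the same outcomes and decide alike. If N ≥ 4n, a mark exists with probability at most 1/4. Hoeffding's inequality and a union bound over the nodes and the O(log n) guesses finish the proof. ∎

## 3. Two deterministic tools

From now on the graph sequence is 2-stable. A *word* is an integer in [0,R), where R = U^{c₀} for a large constant c₀. Tokens are words. For s ≥ 2, put

λ = λ(s) = ⌈log_s R⌉ + 1 ≥ 2.

### 3.1 Sweeps

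Let q ≥ s be prime. Use the base-q digits of a word ξ as the coefficients of a polynomial f_ξ over 𝔽_q, of degree less than λ. For (a,b) ∈ 𝔽_q², the *bucket* (a,b) is the set {ξ : f_ξ(a) = b}. Each word lies in exactly q buckets. Two distinct words share at most λ buckets.

A *sweep* has q² rounds, one for each bucket. In each round, every node broadcasts the smallest word it knows in that bucket, or ∞ if it knows none. It remembers every word it hears.

We also allow a variant in which some nodes are *sources*. A source instead broadcasts a fresh word, never used before. Other nodes remember fresh words but do not forward them or count them as part of the sweep.

**Lemma 3.**

(a) Suppose a non-source knows ξ at the start of a sweep and knows at most m words of the sweep at its end. If q ≥ 2λm, it broadcasts ξ in at least q/2 rounds.

(b) Suppose that in some round the non-sources broadcast d distinct finite values. Then at least d − 1 new pairs (non-source, word it knows) are created. If there is a source, at least d are created.

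*Proof.* (a) At most λm ≤ q/2 of the buckets of ξ contain another word known to the node.

(b) Group the non-sources into classes by the value they broadcast. Put all sources in one further class, with value −∞. Contract each class in the current graph and choose a spanning tree of the result.

Across each tree edge, a node in the class of larger value hears a word it did not know. Indeed, that word is either fresh or smaller than the node's own minimum in the bucket. The resulting pair (node, word) determines both classes, so different tree edges give different pairs. The tree has at least d − 1 edges, and at least d if there is a source. ∎

### 3.2 Balancing

Let L be a positive multiple of 4. Suppose there is at least one source, and each source can create unlimited distinct *symbols*. Every non-source has a *pile* of symbols, initially empty. The *height* h_v of a non-source is the size of its pile. Sources have height L.

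A *step* consists of two rounds on the same graph.

1. Every node broadcasts its height. Order the nodes by (height, identifier). Let lo(v) and hi(v) be the smallest and largest neighbors of v in this order.
2. Every node broadcasts lo(v), hi(v) and one symbol. A source sends a fresh symbol. A non-source sends the top of its pile, if it has one.

Call (u,v) *mutual* if lo(u) = v and hi(v) = u. Call it *active* if, in addition, h_u − h_v ≥ 2. Both endpoints can tell whether the pair is active. For every active pair, the symbol sent by u **moves** to the pile of v.

Each node gives at most one symbol and takes at most one. Heights of non-sources stay in [0, L−1], and the piles are pairwise disjoint.

**Lemma 4.** If there are at least L/4 non-sources, then after L² steps the piles contain at least L²/8 symbols in total.

*Proof.* Let M = Σh_v and E = Σh_v(2L − h_v), with both sums over non-sources. Then M never decreases, and E ≤ 2LM.

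Consider a step that begins with M < L²/8. Fewer than L/4 non-sources have height at least L/2. In particular, some node has height below L/2.

Fix an integer j with L/2 < j ≤ L. By connectivity, some edge uv has h_u ≥ j > h_v. Among such edges, choose one that maximizes the difference between the ranks of u and v in the order. Then (u,v) is mutual, since otherwise replacing v by lo(u), or u by hi(v), would increase the difference.

If this pair is not active, then v is a non-source of height exactly j − 1 ≥ L/2. That can happen for fewer than L/4 values of j. So at least L/4 values of j lie in an interval (h_v, h_u] of an active pair, and

$$\sum_{(u,v)\text{ active}}(h_u-h_v)\ge L/4.$$

If h_v changes by δ_v ∈ {−1,0,1}, its term in E changes by 2(L − h_v)δ_v − δ_v². Sources have L − h = 0, and Σδ_v² is at most twice the number of active pairs. Therefore

$$\Delta E\ge\sum_{\text{active}}\big(2(h_u-h_v)-2\big)\ge\sum_{\text{active}}(h_u-h_v)\ge L/4.$$

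If M < L²/8 after L² steps, this applies to every step. Then E ≥ L³/4 > 2LM, a contradiction. ∎

## 4. Broadcasting g words in about n·g^{2/3} rounds

**Proposition 5.** Let N ≥ n be known, let s ≥ 2 be even, and let N and s be at most polynomial in U. A node can deterministically deliver g = s³ words to all nodes in O(λ²(Ns² + s⁵)) rounds. The schedule depends only on N, s and U.

### 4.1 The procedure Broadcast(s)

Fix a prime P with R < P ≤ 2R. Regard the g words as the coefficients of a polynomial Q over 𝔽_P. A *symbol* is a pair (ξ, Q(ξ)), where the word ξ is its *name*. Any g symbols with distinct names determine Q.

A *source* is a node that knows Q. It creates a fresh symbol by using its identifier and the round number within the call as the name. For large enough c₀ this fits in a word.

Every non-source keeps a *store* of symbols, initially empty. As soon as its store has g symbols, it interpolates Q and becomes a source.

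Put L = s², and let q be a prime in [2λs, 4λs]. Starting in an odd round, run ⌊32N/s²⌋ + 1 *epochs*. Each epoch has two parts.

1. **Balance.** Empty all piles and run L² balancing steps. Stores do not change during these steps. Afterwards, each non-source adds its pile to its store and is called the *owner* of those symbols. The i-th symbols of all the piles form *layer i*.
2. **Spread.** For i = 1,…,L, run one sweep on the symbols of layer i, using their names as the words. Sources broadcast fresh symbols, flagged as such. Non-sources store everything they hear.

After the last epoch, the sources broadcast fresh symbols for gL/4 more rounds.

An epoch lasts 2L² + Lq² = O(λ²s⁴) rounds. This number is even, so the balancing steps stay aligned with the 2-stable sequence. The total time is as claimed.

### 4.2 Correctness

Give a non-source a score equal to the size of its store, which is less than g. Give a source the score 2g. The total score Φ never decreases and is at most 2gn.

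A node that becomes a source gains more than g. Hence:

(∗) A round that creates d new pairs (non-source, stored symbol) increases Φ by at least min(d, g).

**Lemma 6.** An epoch that begins with at least L/4 non-sources increases Φ by at least s⁵/16.

*Proof.* Put m = s⁴/16, which is an integer. By Lemma 4, the layers contain at least 2m symbols in total. All of them were created in this epoch. A symbol of layer i enters a store only at its owner or during sweep i.

Call a symbol of layer i *quiet* if, at the end of the epoch, its owner is still a non-source and stores at most s symbols of layer i.

*Case 1: at least m symbols are not quiet.* An owner that becomes a source gains more than g = sL, and it owns fewer than L symbols. Any other owner gains more than s for each of its non-quiet symbols, because these lie in different layers. In total, Φ increases by at least sm = s⁵/16.

*Case 2: at least m symbols are quiet.* Choose exactly m quiet symbols, and let m_i of them lie in layer i. For a round ρ of sweep i, let z_ρ be the number of chosen layer-i symbols in that round's bucket. Let d_ρ ≤ z_ρ be the number of these that are broadcast by their owners.

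Lemma 3(a), and the fact that two words share at most λ buckets, give the following bounds for sweep i:

$$\sum_\rho d_\rho\ge m_iq/2\ge\lambda s\,m_i,\qquad \sum_\rho z_\rho(z_\rho-1)\le\lambda m_i^2.$$

For integers z ≥ 0 we have max(z − g, 0) ≤ z(z−1)/(2g). Indeed, if z = g + e with e ≥ 1, then

z(z−1) − 2ge = g(g−1) + e(e−1) ≥ 0.

By Lemma 3(b) and (∗), round ρ therefore increases Φ by at least

$$\min(d_\rho,g)\ge d_\rho-\frac{z_\rho(z_\rho-1)}{2g}.$$

Sum over all rounds of all sweeps. Using Σm_i² ≤ m² and m/(2g) = s/32,

$$\Delta\Phi\ge\lambda sm-\frac{\lambda m^2}{2g}=\frac{31}{32}\lambda sm\ge sm.\qquad∎$$

By Lemma 6, at most 2gn/(s⁵/16) = 32n/s² epochs can begin with L/4 or more non-sources. So fewer than L/4 non-sources remain after the last epoch.

In each of the final gL/4 rounds, if a non-source remains, some non-source is adjacent to a source and gains a symbol. Each needs at most g symbols, so all of them become sources. This proves Proposition 5. ∎

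## 5. Gossip

### 5.1 Gathering

Call a token *retired* once it has been announced to all nodes, and *live* otherwise. All nodes know which tokens are retired. Every live token is known to at least one node.

**Lemma 7.** Let N ≥ n, g = s³ and 32λg ≤ κ ≤ 2N. Suppose at least κ/2 tokens are live. Then after O(λ²g²N/κ) rounds, on a fixed schedule, some node knows g live tokens.

*Proof.* Take a prime q in [2λg, 4λg], so that κ ≥ 8q. Run ⌈8Ng/(κq)⌉ sweeps on the live tokens, with no sources. This takes at most 8Ngq/κ + q² rounds, which is within the stated bound.

Suppose every node ends with fewer than g live tokens. By Lemma 3(a), in each sweep every live token is broadcast in at least q/2 rounds. By Lemma 3(b), each sweep then creates at least

(κ/2)(q/2) − q² ≥ κq/8

new pairs (node, live token). The sweeps together create at least Ng pairs. But fewer than ng such pairs exist at the end, a contradiction. ∎

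### 5.2 Gossip with a known size bound

**Proposition 8.** Suppose the nodes know N ≥ n and a power of two k ≤ 2N that bounds the number of tokens. Then gossip can be solved deterministically in O(N k^{3/4} (log U / log 2k)²) rounds, on a schedule that depends only on N, k and U.

*Proof.* Run stages κ = k, k/2, …. We maintain that stage κ begins with at most κ live tokens. In stage κ, put s = 2⌈κ^{1/4}⌉, g = s³ and λ = λ(s).

If κ < 32λg, run κ floods, each of which retires the smallest live token, and stop. This costs Nκ = O(λNκ^{3/4}) rounds. This case occurs at the latest when κ = 1.

Otherwise, repeat the following ⌈κ/g⌉ times.

1. Run the procedure of Lemma 7.
2. Flood the smallest identifier among the nodes that know at least g live tokens.
3. That node sends its g smallest live tokens by Broadcast(s), and they are retired. If there is no such node, everyone waits for the same number of rounds.

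Every repetition that begins with at least κ/2 live tokens retires g of them. So the stage ends with fewer than κ/2 live tokens.

By Lemma 7 and Proposition 5, a repetition costs O(λ²Nκ^{1/2}) rounds. There are O(κ^{1/4}) repetitions, so the stage costs O(λ²Nκ^{3/4}). Finally, λ = O(log U / log 2κ), and

$$\sum_{i=0}^{I}\frac{2^{3i/4}}{(i+1)^2}=O\Big(\frac{2^{3I/4}}{(I+1)^2}\Big).$$

Summing over the stages gives the bound. ∎

This proves the second statement of Theorem 2.

### 5.3 Unknown n: proof of Theorem 2

Each node's token is its identifier together with its input. For the guesses N = 2, 4, 8, …, run Proposition 8 from scratch with k = N. If N < n the outcome may be meaningless. The nodes nevertheless follow the fixed schedule and discard malformed data. They then test the guess as follows.

1. Flood the smallest identifier for N rounds. Let ℓ(v) be the value that v obtains.
2. Each node v with ℓ(v) = v makes a list of the identifiers in the tokens it knows, truncated to N entries. Run Broadcast(2⌈N^{1/3}⌉), with these nodes as initial sources and their padded lists as data. Every node v tags its messages with ℓ(v) and ignores messages with other tags.
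3. Node v takes the label ℓ(v) if it has obtained a list containing its own identifier. Otherwise it takes the label ⊥.
4. For N rounds, every node broadcasts its label. A node that hears a different label changes its own to ⊥. At the end, a node accepts if its label is not ⊥.

Suppose N ≥ n. Then gossip succeeded, there is a single tag, and the list is complete. All nodes accept.

Suppose N < n. By induction on rounds, every symbol tagged ℓ is a true evaluation of the polynomial of node ℓ. So every node that decodes under tag ℓ obtains the true list of ℓ. Hence at most N nodes take the label ℓ.

These nodes form a proper subset of V. By connectivity, that subset loses a member in every round of step 4 until it is empty. So all nodes reject, and they move to the next guess together.

The algorithm thus halts, with correct output, at the first guess N ≥ n, which is less than 2n. The test for guess N costs O(N^{5/3}(log U / log 2N)²) rounds. The total time is

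$$\sum_{N=2^i<2n}O\Big(N^{7/4}\Big(\frac{\log U}{\log 2N}\Big)^2\Big)=O(n^{7/4}).\qquad∎$$

### 5.4 Token forwarding: proof of Theorem 3

Obtain N from Lemma 2 and run Proposition 8 with k = N. Coding is used only inside Broadcast, which we modify as follows.

To send a batch of g tokens, let s′ be the least even integer with s′³ ≥ Cg ln U, for a large constant C. Run Broadcast(s′). A fresh symbol now consists of its name and one token of the batch, chosen uniformly and independently by its creator. A node becomes a source when it has stored s′³ distinct names. Every message carries at most one token, unaltered.

Consider an ideal execution in which a node is simply given the whole batch when it reaches s′³ names. In this execution, the movement of names never depends on the tokens attached to them. The batches, and the set of names that each node collects, are therefore determined by the graph sequence and the initial placement. By the proof of Proposition 5, every node becomes a source in every call.

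Since the adversary is oblivious, the tokens attached to a node's first s′³ names are independent and uniform. They miss some token of the batch with probability at most

g(1 − 1/g)^{s′³} ≤ gU^{−C}.

There are n nodes and O(N) calls. So w.h.p. every node already has the whole batch at the moment it becomes a source. In that event the real execution coincides with the ideal one.

In stage κ we have s′ = O(κ^{1/4} log^{1/3} U). A call therefore costs

O(λ²(Nκ^{1/2} log^{2/3} U + κ^{5/4} log^{5/3} U)) = O(λ²Nκ^{1/2} log^{2/3} U)

rounds, where we used κ ≤ N and log U = O(log N). Summing as in Proposition 8 gives O(n^{7/4} log^{2/3} n). ∎

## 6. What remains open

We do not claim that the exponents 5/3 and 7/4 are optimal. Two questions also remain open when the graph changes every round and no preliminary exchange is allowed. The first is whether counting can be subquadratic against an adaptive adversary. The second is whether gossip can be subquadratic even against an oblivious one.
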